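\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title{\textbf{Smoothing Lipschitz contact homeomorphisms:\\ the case of three-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a smoothing lemma for non-differentiable maps between contact three-manifolds. It implies that a bi-Lipschitz homeomorphism of closed contact three-manifolds which preserves the contact planes almost everywhere is a uniform limit of smooth contactomorphisms, whatever its Lipschitz constant. The same holds for a homeomorphism which is bi-Lipschitz for the Carnot--Carath\'eodory distances, provided that its Riemannian modulus of continuity is $o(t^{1/2})$; the bound $O(t^{1/2})$ is automatic. In particular, tightness and the contactomorphism type are Lipschitz invariants in dimension three.
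\end{abstract}

\section{Introduction}

The core of this paper is a method for smoothing a rough map between contact three-manifolds. We solve Beltrami equations in many small flat boxes and glue the solutions with partitions of unity. The glued map is no longer contact, but its error is small enough to be removed by a short isotopy. The method does not require the map to be close to a smooth one in any norm involving derivatives. We first describe what it gives. All contact manifolds below are smooth, connected, coorientable and without boundary.

\smallskip
{\it Lipschitz contact homeomorphisms}

There are two natural ways to say that a homeomorphism is contact. One can ask that it be a uniform limit of smooth contactomorphisms, which is the definition used in $C^0$ contact topology. If it is bi-Lipschitz, one can instead ask that its derivative preserve the contact planes almost everywhere. The second condition is the one that can be checked on a given map, but the rigidity theorems are known under the first. To our knowledge, it was open whether the second implies the first, in any dimension. Section~\ref{s.main} reviews the earlier work.

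We settle this in dimension three: ``\emph{A bi-Lipschitz homeomorphism between closed contact three-manifolds which preserves the contact planes almost everywhere is a uniform limit of smooth contactomorphisms.}'' There is also a local version for open manifolds.

\smallskip
{\it Sub-Riemannian bi-Lipschitz maps}

A wider class consists of the homeomorphisms which are bi-Lipschitz for the Carnot--Carath\'eodory distances. Every such map is H\"older of exponent $1/2$ for the Riemannian distances. We show that any uniform gain over this bound is enough: ``\emph{If a Carnot--Carath\'eodory bi-Lipschitz homeomorphism between closed contact three-manifolds has Riemannian modulus of continuity $o(t^{1/2})$, then it is a uniform limit of smooth contactomorphisms.}''

\smallskip
{\it Invariants}

As a consequence, the Lipschitz and smooth classifications of closed contact three-manifolds coincide. In particular: ``\emph{There is no bi-Lipschitz contact homeomorphism between a tight and an overtwisted three-manifold.}''

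\section{The Smoothing Lemmas}\label{s.lemmas}

We start in the plane. Write $D_R$ for the open disc of radius $R$ about $0$ in $\C$. A map $h$ of class $W^{1,2}_{\rm loc}$ is \emph{$\mu$-holomorphic} if $\bar\partial h=\mu\,\partial h$. We need the following classical results on this equation (see \cite{AB}, \cite{ES} and \cite[Chapters 5 and 15]{AIM}).

\begin{theorem}\label{t.AB}
Fix $R>0$ and $\kappa<1$. For every measurable $\mu$ supported in $D_R$ with $|\mu|\le\kappa$, there is a unique $\mu$-holomorphic quasiconformal homeomorphism $u_\mu$ of $\C$ with $u_\mu(w)=w+O(1/w)$ at infinity. Moreover:
\begin{enumerate}
\item[(a)] The maps $u_\mu$ are bounded in $W^{1,2}_{\rm loc}$. Every sequence of them has a subsequence which converges locally uniformly, together with the inverses, to a quasiconformal homeomorphism.
\item[(b)] The $\mu$-holomorphic maps on an open set are the maps $\Phi\circ u_\mu$ with $\Phi$ holomorphic.
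\item[(c)] If $\mu_z(w)$ is smooth in $w$ and in a real parameter $z$, then each $u_{\mu_z}$ is a diffeomorphism and $u_{\mu_z}(w)$ is smooth in $(w,z)$. Convergence of such families $\mu_z$ in $C^\infty_{\rm loc}$ implies convergence of the solutions in $C^\infty_{\rm loc}$.
\end{enumerate}
\end{theorem}

We also use three standard facts. Quasiconformal maps preserve null sets. A quasiconformal map with $\bar\partial h=0$ almost everywhere is holomorphic. A quasiconformal homeomorphism of $\C$ with $|\bar\partial h|\le\kappa|\partial h|$ is a locally uniform limit of smooth diffeomorphisms satisfying the same inequality (mollify its Beltrami coefficient).

Fix $\La\ge1$ and put
\[
\kappa=\frac{\La^2-1}{\La^2+1},\qquad T=10\La^2 .
\]
Let $\SF$ be the set of orientation preserving $\La$-bi-Lipschitz homeomorphisms of $\C$ fixing $0$. It is compact, and its elements satisfy $|\bar\partial F|\le\kappa|\partial F|$.

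Fix smooth functions $\psi,\tilde\psi:\C\to[0,1]$, equal to $1$ on $D_{2T}$ and $D_{4T}$ respectively, and compactly supported in $D_{3T}$ and $D_{5T}$ respectively. Given a smooth $\mu$ on $D_{5T}$ with $|\mu|<1$, let $u=u_{\tilde\psi\mu}$. For a continuous $F:D_{3T}\to\C$ define
\begin{equation}\label{e.P}
P_\mu F(w)=\frac1{2\pi i}\int\frac{F\,du\wedge d\psi}{u-u(w)},\qquad w\in D_{2T}.
\end{equation}
This is a holomorphic function of $u(w)$, so it is smooth and $\mu$-holomorphic. By the Cauchy--Pompeiu formula in the coordinate $u$, we have $P_\mu F=F$ whenever $F$ is $\mu$-holomorphic on $D_{3T}$. If $|\mu|\le\kappa$, Theorem~\ref{t.AB}(a) gives
\begin{equation}\label{e.Pbound}
\sup_{D_{3T/2}}|P_\mu F|\le C(\La)\sup_{D_{3T}}|F|.
\end{equation}

The first lemma turns smooth approximations of $F$ on separate pieces into a single smooth embedding. The derivatives of the approximations on neighbouring pieces may be unrelated.

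\begin{lemma}[Planar Smoothing Lemma]\label{l.planar}
Given $n\ge1$ and $\eta>0$, there is $\delta\in(0,1)$ with the following property. Let $F\in\SF$, and let $\mu$ be smooth on $D_{5T}$ with $|\mu|\le\kappa$. Let $\Sigma$ be a union of at most $n$ circles with radii in $[0,1]$ and centres in $\overline{D}_{4T+2}$. Suppose that on every disc $D\subset D_{4T}$ at distance more than $2\sqrt\delta$ from $\Sigma$ there is a $\mu$-holomorphic map $h$ with $|h-F|\le\delta$. Then $P_\mu F$ is an orientation preserving smooth embedding of $D_T$, and $|P_\mu F-F|\le\eta$ on $D_T$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $F_k,\mu_k,\Sigma_k$ with $\delta_k\to0$. Let $u_k=u_{\tilde\psi\mu_k}$. After passing to a subsequence, $F_k\to F$, $u_k\to u$ and $u_k^{-1}\to u^{-1}$ locally uniformly. Also $\Sigma_k$ converges to a finite union $\Sigma$ of circles and points.

Let $D$ be a disc with closure in $D_{4T}\setminus\Sigma$. For large $k$ there are $\mu_k$-holomorphic maps $h_k$ on $D$ with $h_k\to F$. The maps $h_k\circ u_k^{-1}$ are holomorphic, so $\Phi=F\circ u^{-1}$ is holomorphic on $u(D)$. Thus the quasiconformal map $\Phi$ is holomorphic on $u(D_{4T})$ off the null set $u(\Sigma)$, and hence on all of $u(D_{4T})$.

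For large $k$ the map $\Phi\circ u_k$ is $\mu_k$-holomorphic on $D_{3T}$, and it converges uniformly to $F$ there. By \eqref{e.Pbound},
\[
P_{\mu_k}F_k=\Phi\circ u_k+P_{\mu_k}(F_k-\Phi\circ u_k)\longrightarrow F
\quad\text{uniformly on }D_{3T/2}.
\]
So the holomorphic maps $(P_{\mu_k}F_k)\circ u_k^{-1}$ converge to the injective map $\Phi$ on $u(D_{4T/3})$. For large $k$ they are therefore injective on $u(D_{5T/4})$, which contains $u_k(D_T)$. Hence the conclusion holds for large $k$, a contradiction.
\end{proof}

\begin{remark}
The mechanism of this proof is the locality of $G$-convergence for elliptic equations; compare \cite[Chapter 16]{AIM}.
\end{remark}

\subsection{Flat Charts in a Contact Three-Manifold}

Let $(M,\xi=\ker\alpha)$ be a contact three-manifold. Choose a metric $e$ on $\xi$ whose area form is $d\alpha|_\xi$, and extend it by zero along the Reeb field. Let $d$ be the distance of the Riemannian metric $e+\alpha^2$. Let $d_c$ be the \emph{Carnot--Carath\'eodory distance}, the infimum of the lengths of curves tangent to $\xi$ joining two points. Locally $d\le d_c\le Cd^{1/2}$ (see \cite{Gr}). Objects on a second manifold $(M',\xi'=\ker\alpha')$ carry a prime.

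We call a homeomorphism $f:M\to M'$ \emph{admissible} if:
\begin{enumerate}
\item[(H1)] $f$ is locally bi-Lipschitz from $d_c$ to $d_c'$;
\item[(H2)] $d'(f(p),f(q))=o\big(d(p,q)^{1/2}\big)$ as $d(p,q)\to0$, uniformly on compact sets.
\end{enumerate}
Neither condition depends on the choices made. For the rest of this section, fix an admissible $f$ and connected compact sets $Q_0,Q_1,Q_2,Q_3\subset M$, each contained in the interior of the next. If $M$ is closed, they may all be equal to $M$.

Write points of $\R^3$ as $P=(w,z)$ with $w=x+iy$, and put $w\wedge w'=xy'-yx'$. The form $dz+\frac12w\wedge dw$ is preserved by the Heisenberg translations
\[
(w,z)\mapsto\big(w_0+w,\;z_0+z-\tfrac12w_0\wedge w\big)
\]
and by $SL(2,\R)$ acting on $w$. Composing finitely many Darboux charts with these maps, we obtain for every $p\in Q_3$ a chart $\phi_p$ such that
\[
\phi_p(0)=p,\qquad \phi_p^*\alpha=dz+\tfrac12w\wedge dw,\qquad D\phi_p(0)\text{ is an isometry}.
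\]
These charts are defined on a fixed ball. They and their inverses have uniformly bounded derivatives of every order. Choose charts $\phi'_q$, $q\in f(Q_3)$, in the same way.

By (H2) there is a continuous function $\eps(r)$, tending to $0$ with $r$, such that every map $(\phi'_{f(p)})^{-1}\circ f\circ\phi_p$ sends points $P,P'$ near $0$ with $|P-P'|\le r$ to points at distance at most $\eps(r)|P-P'|^{1/2}$. Put
\[
\tau=\max\{\sqrt r,\eps(r)\},\qquad s=r^2/\tau .
\]
As $r\to0$ we have
\begin{equation}\label{e.scales}
\tau\to0,\qquad s/r\to0,\qquad \eps(r)\tau^{-1/2}\to0 .
\end{equation}
The \emph{flat chart} at $p$ is $\phi_{p,r}(w,z)=\phi_p(rw,sz)$. Its unit box is much flatter than a Riemannian ball, but much taller than a Carnot--Carath\'eodory ball. In this chart
\begin{equation}\label{e.forms}
s^{-1}\alpha=dz+\tfrac\tau2\,w\wedge dw,\qquad r^{-2}d\alpha=dx\wedge dy .
\end{equation}
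Consequently the metric $G_r=r^{-2}e+s^{-2}\alpha^2$ converges in flat charts to the Euclidean metric, in $C^\infty_{\rm loc}$ and uniformly in $p$. We define $\phi'_{q,r}$ and $G'_r$ with the same $r$ and $s$.

A \emph{blow-up} is a sequence $(p_k,r_k)$ with $p_k\in Q_3$ and $r_k\to0$. We pass to subsequences freely and often omit $k$. If every blow-up has a subsequence along which some statement holds, then that statement holds for all $p$ once $r$ is small.

\begin{lemma}\label{l.charts}
Let $(p_k,r_k)$ and $(\bar p_k,r_k)$ be blow-ups such that $\phi_{p_k,r_k}^{-1}(\bar p_k)$ is bounded. Along a subsequence, $\phi_{p_k,r_k}^{-1}\circ\phi_{\bar p_k,r_k}$ converges in $C^\infty_{\rm loc}$ to a map
$(w,z)\mapsto(e^{i\vartheta}w+w_0,\,z+z_0)$.
\end{lemma}

\begin{proof}
The map $\phi_p^{-1}\circ\phi_{\bar p}$ preserves the contact form, and hence the Reeb field $\partial_z$. So it has the form $(\Theta(w),z+S(w))$, where $\Theta$ preserves area and $dS=\frac12(w\wedge dw-\Theta\wedge d\Theta)$. Since $\Theta(0)=O(r)$, we have $dS=O(r)$ where $|w|=O(r)$. In flat charts the map becomes
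\[
\big(r^{-1}\Theta(rw),\;z+s^{-1}S(rw)\big).
\]
All derivatives of $s^{-1}S(rw)$ are $O(r^2/s)=O(\tau)$. The derivatives of $r^{-1}\Theta(rw)$ of order at least two are $O(r)$. Finally, $D\Theta(0)$ is within $O(r)$ of a rotation, because both charts are isometric at their centres.
\end{proof}

\subsection{Blow-ups of an Admissible Map}

Write
\[
f_{p,r}=(\phi'_{f(p),r})^{-1}\circ f\circ\phi_{p,r}=(W,Z).
\]
By the usual formula for the Heisenberg distance \cite{Gr}, in a flat chart $d_c/r$ is uniformly comparable to
\[
\nu(P,P')=|w-w'|+\tau^{-1/2}\big|z'-z+\tfrac\tau2\,w\wedge w'\big|^{1/2}.
\]
So there is a constant $\La\ge1$ such that, on any bounded set and for small $r$,
\begin{gather}
\La^{-1}\nu(P,P')\le\nu\big(f_{p,r}(P),f_{p,r}(P')\big)\le\La\,\nu(P,P'),\label{e.H1}\\
|W(w,z)-W(w,z')|\le\eps(r)\,\tau^{-1/2}|z-z'|^{1/2}.\label{e.H2}
\end{gather}
From now on $\kappa$, $T$ and $\SF$ are those associated with this $\La$.

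\begin{lemma}\label{l.blowup}
After replacing $\alpha'$ by $-\alpha'$ if necessary, every blow-up has a subsequence along which $f_{p,r}$ converges locally uniformly to a map
\[
\hat f(w,z)=(F(w),\lambda z),\qquad F\in\SF,\quad\La^{-2}\le\lambda\le\La^2 .
\]
\end{lemma}

\begin{proof}
\emph{The limit is a product.} Let $P=(w,z)$ and $P'=(w',z')$ range over a bounded set, and put $P''=(w',z-\frac\tau2w\wedge w')$. Then $\nu(P,P'')=|w-w'|$. By \eqref{e.H1}, \eqref{e.H2} and \eqref{e.scales},
\[
|W(P)-W(P')|\le\La|w-w'|+o(1).
\]
Since $W(0)=0$, a subsequence of the maps $W$ converges locally uniformly to a $\La$-Lipschitz map $F(w)$ with $F(0)=0$.

As $W$ is locally bounded, \eqref{e.H1} also gives $Z(P'')-Z(P)=O(\tau)$. The points $P''$ and $P'$ lie on one vertical line, at a distance $\Delta=|z-z'|+O(\tau)$. By \eqref{e.H1} and \eqref{e.H2},
\[
(\La^{-1}-\eps(r))^2\Delta-O(\tau)\le|Z(P')-Z(P'')|\le\La^2\Delta+O(\tau).
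\]
So a subsequence of the functions $Z$ converges locally uniformly to a function $\zeta(z)$. This function is $\La^2$-bi-Lipschitz and $\zeta(0)=0$.

\emph{The map $F$ is bi-Lipschitz.} Fix $w,w'$ and let $P=(w,0)$. The continuous function
\[
v\mapsto Z(w',v)-Z(P)+\tfrac\tau2\,W(P)\wedge W(w',v)
\]
converges uniformly on $[-1,1]$ to $\zeta$. So for small $r$ it vanishes at some $v\in[-1,1]$. For this $v$,
\[
|W(P)-W(w',v)|=\nu\big(f_{p,r}(P),f_{p,r}(w',v)\big)\ge\La^{-1}|w-w'| .
\]
Hence $F$ is $\La$-bi-Lipschitz. Its image is open and closed, so it is onto.

\emph{The function $\zeta$ is linear.} Let $c$ be a positively oriented circle in $\C$ enclosing an area $a$. Let $a'=\frac12\int_{c}F\wedge dF$ be the signed area enclosed by $F\circ c$. Lift $c$ to a curve satisfying $dz=-\frac\tau2w\wedge dw$, starting at a height $z_0$ and going $m=\lfloor1/\tau\rfloor$ times around $c$. This curve stays in a bounded set, and it ends at the height $z_0-m\tau a$, which tends to $z_0-a$.

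The lift is Lipschitz for $\nu$, with a constant independent of $r$. By \eqref{e.H1} so is its image under $f_{p,r}$. Summing over fine partitions, we see that the image satisfies $dZ=-\frac\tau2W\wedge dW$. On each turn, $W$ traces a path of bounded length which is uniformly close to $F\circ c$. An integration by parts shows that $\frac12\int W\wedge dW=a'+o(1)$ on each turn, with an error uniform over the turns. Adding the $m$ turns and passing to the limit, we obtain
\[
\zeta(z_0)-\zeta(z_0-a)=a' .
\]
The right side does not depend on $z_0$, and $a>0$ is arbitrary. Therefore $\zeta(z)=\lambda z$ and $a'=\lambda a$. In particular $F$ preserves orientation exactly when $\lambda>0$.

\emph{The sign of $\lambda$.} Let $p^s$ be the image of $p$ under the time $s$ map of the Reeb flow. The function
\[
\sigma(p,r)=\alpha'\big(\exp_{f(p)}^{-1}f(p^s)\big)
\]
is continuous in $(p,r)$ and equals $sZ(0,1)+O(r^2)$. Thus $\sigma/s\to\lambda$ along any convergent blow-up. It follows that $\sigma$ does not vanish for small $r$, and so it has constant sign, since $Q_3$ is connected. If this sign is negative, replace $\alpha'$ by $-\alpha'$ and compose the charts $\phi'_q$ with $(x,y,z)\mapsto(x,-y,-z)$.
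\end{proof}

The maps $f_{p,r}$ are injective and $\hat f$ is a homeomorphism of $\R^3$. By a degree argument, their inverses therefore converge locally uniformly to $\hat f^{-1}$.

\subsection{A Smoothing Lemma in Dimension Three}

\begin{lemma}[Smoothing Lemma]\label{l.smoothing}
For small $r$ there are smooth maps $g_r:\inter Q_1\to M'$ with the following properties.
\begin{enumerate}
\item[(i)] For every $p$, the point $g_r(p)$ lies in the unit ball of the chart $\phi'_{f(p),r}$.
\item[(ii)] Every blow-up with $p_k\in\inter Q_1$ has a subsequence along which the derivative at $0$ of $(\phi'_{f(p),r})^{-1}\circ g_r\circ\phi_{p,r}$ converges to a matrix
\[
\begin{pmatrix}A&*\\0&\lambda\end{pmatrix},\qquad\det A>0,\quad\lambda>0,
\]
where the blocks correspond to the splitting $\R^3=\C\times\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first fix the constants. Let $\tilde\rho:\R^3\to[0,1]$ be smooth and radial, equal to $1$ on the unit ball and supported in the ball of radius $2$. Consider a $\frac12$-separated set $\{q_b\}\subset\R^3$ and the functions
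\[
\chi_b=\tilde\rho(\cdot-q_b)\Big/\sum_{b'}\tilde\rho(\cdot-q_{b'}).
\]
There is an absolute constant $c_0\ge2$ such that $\sum_b|\nabla\chi_b|\le c_0$ wherever the denominator is at least $1$. Put $\eta=1/(4c_0)$, so that $\eta\le1/8$. Let $n$ bound the number of points of a $\frac12$-separated set within distance $2$ of a horizontal disc of radius $4T$. Let $\delta$ be given by Lemma~\ref{l.planar} for these $n$ and $\eta$.

Since $\SF$ is compact, there is a finite set $\SH$ of smooth diffeomorphisms of $\C$, satisfying $|\bar\partial h|\le\kappa|\partial h|$, such that every $F\in\SF$ is within $\delta/2$ of one of them on $D_2$. None of these data depends on $r$.

\smallskip
\noindent\textbf{1. A conformal structure on $\xi$.}
Let $\{p_a\}$ be a maximal $\frac12$-separated subset of $Q_3$ for the metric $G_r$, and order it arbitrarily. By Lemma~\ref{l.blowup}, for small $r$ we can choose $h_a\in\SH$ within $\delta$, on $D_2$, of the map $W(\cdot,0)$ associated with $f_{p_a,r}$. In the chart $\phi_{p_a,r}$ we identify $\xi$ with $\C$ through $dw$, and we define a positive quadratic form on $\xi$ by $\gamma_a=|dh_a|^2$.

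Fix a smooth radial $\rho:\R^3\to[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $1+\delta$. Put
\[
\rho_a=\rho\circ\phi_{p_a,r}^{-1},\qquad
\theta_a=\rho_a\prod_{a'<a}(1-\rho_{a'}),\qquad
\gamma=\sum_a\theta_a\gamma_a .
\]
The unit balls of the charts cover $Q_3$, so $\sum\theta_a=1$ there. In a flat chart, $\gamma$ is proportional to $|dw+\mu_z(w)\,d\bar w|^2$ for a unique smooth $\mu$ with $|\mu|<1$.

Consider a blow-up with centres in $Q_2$, and let $\hat f=(F,\lambda z)$ be the limit of $f$. Along a subsequence, the net points converge locally to a $\frac12$-separated set $\{c_a\}\subset\R^3$. On each bounded set their order and the maps $h_a\in\SH$ become constant. By Lemma~\ref{l.charts}, $\mu$ converges in $C^\infty_{\rm loc}$ to a limit $\hat\mu$.

\smallskip
\noindent\textbf{Claim.} \emph{For every $z$, the pair $F,\hat\mu_z$ satisfies the hypotheses of Lemma~\ref{l.planar}.}

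\smallskip
The condition $|\mu|\le\kappa$ says that the eigenvalues of the quadratic form have ratio at most $\La^4$. The positive forms with this property make up a convex cone, invariant under rotations. Hence $|\hat\mu|\le\kappa$.

At most $n$ of the shells $\{1\le|P-c_a|\le1+\delta\}$ meet $D_{4T}\times\{z\}$. Each of them meets the plane at height $z$ within distance $\sqrt{3\delta}$ of a circle of radius at most $1$, possibly a point. Let $\Sigma$ be the union of these circles. On a disc $D\subset D_{4T}$ at distance more than $2\sqrt\delta$ from $\Sigma$, the limit of each $\rho_a$ is identically $0$ or identically $1$. So a single $\theta_a$ has limit $1$ on $D\times\{z\}$, and this set lies in the unit ball about $c_a$.

Let $F_a$ be the planar part of the limit of $f_{p_a,r}$. By Lemma~\ref{l.charts}, applied in $M$ and in $M'$, we have $F=\iota'\circ F_a\circ\iota^{-1}$ for orientation preserving isometries $\iota,\iota'$ of $\C$. Then $h=\iota'\circ h_a\circ\iota^{-1}$ is $\hat\mu_z$-holomorphic on $D$, and $|h-F|\le\delta$ there. This proves the claim.

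\smallskip
\noindent\textbf{2. Local smoothings.}
Let $\{q_b\}$ be a maximal $\frac12$-separated subset of $f(Q_2)$ for $G'_r$, and let $p_b=f^{-1}(q_b)$. In the charts $\phi_{p_b,r}$ and $\phi'_{q_b,r}$, where $f=(W,Z)$, define
\[
g_b(w,z)=\Big(P_{\mu_z}\big[W(\cdot,0)\big](w),\;Z(0,1)\,z\Big),\qquad|w|<T,\ |z|<T .
\]
By \eqref{e.P} and Theorem~\ref{t.AB}(c), the map $g_b$ is smooth. For the same reason, along a subsequence of any blow-up centred at points $p_b$, it converges in $C^1_{\rm loc}$ to $(P_{\hat\mu_z}F(w),\lambda z)$. The claim and Lemma~\ref{l.planar} give three properties of this limit:
\begin{itemize}
\item its vertical component equals that of $\hat f$;
\item it is within $\eta$ of $\hat f$;
\item on each horizontal plane, its horizontal component is an orientation preserving $\hat\mu_z$-holomorphic embedding.
\end{itemize}
By Lemma~\ref{l.charts}, these properties persist in any flat charts centred at a point at bounded distance and at its image under $f$.

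\smallskip
\noindent\textbf{3. Gluing.}
Let $\chi_b$ be the partition of unity on $f(Q_2)$ obtained by normalizing the functions $\tilde\rho\circ(\phi'_{q_b,r})^{-1}$. For $p\in Q_1$ and $q$ in the closed unit ball $B$ of the chart $\phi'_{f(p),r}$, put
\[
V_p(q)=\sum_b\chi_b(q)\,\exp_q^{-1}\big(g_b(p)\big),
\]
where $\exp$ refers to $G'_r$. We shall define $g_r(p)$ as the zero of this vector field.

Consider a blow-up with centres $p\in Q_1$, and work in the charts at $p$ and $f(p)$. Only boundedly many $\chi_b$ have support meeting $B$. For these indices the limit of $q_b$ has norm at most $3$, so the limit of $p_b$ has norm at most $3\La^2$. As $3\La^2+2\La<T$, the map $g_b$ is defined on a neighbourhood of $\overline D_{2\La}\times\{0\}$ for small $r$. In particular $V_p$ is well defined. Write $\hat g_b$ and $\hat\chi_b$ for the limits. They satisfy
\[
\hat g_b(w,z)=(H_b(w,z),\lambda z),\qquad|H_b(w,z)-F(w)|\le\eta .
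\]

The map $q\mapsto q+V_p(q)$ converges in $C^1(B)$ to $q\mapsto\sum_b\hat\chi_b(q)\hat g_b(0)$. This limit takes values in the ball of radius $\eta$, and its derivative has norm at most $c_0\eta=1/4$. So for small $r$ the map $q\mapsto q+V_p(q)$ is a contraction of $B$ into the ball of radius $1/2$. Hence $V_p$ has a unique zero $g_r(p)$ in $B$, and this zero is non-degenerate.

The zero lies at $G'_r$-distance less than $2/3$ from $f(p)$, and it is the only one within distance $3/4$. This description does not refer to the chart. Since $V_p(q)$ is smooth in $(p,q)$, the implicit function theorem shows that $g_r$ is smooth. Property (i) holds by construction.

\smallskip
\noindent\textbf{4. The derivative.}
In the same blow-up, the equation defining $g_r$ converges, together with its first derivatives, to
\[
q=\sum_b\hat\chi_b(q)\,\hat g_b(P).
\]
Let $q_*$ be its solution for $P=0$. By implicit differentiation, the derivative in (ii) converges to
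\[
(I-E)^{-1}\sum_b\hat\chi_b(q_*)\,D\hat g_b(0),\qquad
E=\sum_b\hat g_b(0)\otimes\nabla\hat\chi_b(q_*).
\]
We have $\|E\|\le1/4$. The last row of $E$ vanishes, because every $\hat g_b(0)$ is horizontal. So the limit has the required triangular form, with last diagonal entry $\lambda$ and with
\[
A=(I-E')^{-1}\sum_b\hat\chi_b(q_*)\,D_wH_b(0,0).
\]
Here $E'$ is the horizontal block of $E$, and $\det(I-E')>0$.

Fix one of the indices, $b_0$. Since $|F|\ge2$ on $\partial D_{2\La}$, the embedding $H_{b_0}(\cdot,0)$ maps $D_{2\La}$ onto a set containing $D_1$. All the maps $H_b(\cdot,0)$ are holomorphic for the same coefficient $\hat\mu_0$. Therefore
\[
\Psi_b=H_b(\cdot,0)\circ H_{b_0}(\cdot,0)^{-1}
\]
is holomorphic on $D_1$, and $|\Psi_b(v)-v|\le2\eta\le1/4$. At the point $v_0=H_{b_0}(0,0)$, which has modulus at most $1/8$, Cauchy's estimate gives $|\Psi_b'(v_0)-1|\le1/2$. Consequently
\[
\sum_b\hat\chi_b(q_*)\,D_wH_b(0,0)=\Big(\sum_b\hat\chi_b(q_*)\,\Psi_b'(v_0)\Big)D_wH_{b_0}(0,0),
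\]
and the factor in parentheses is a non-zero complex number. Since $H_{b_0}(\cdot,0)$ is an orientation preserving embedding, $\det A>0$.
\end{proof}

\begin{remark}
Several of the devices above are borrowed. The use of a finite family of smooth models to obtain uniform bounds is familiar from Tukia and V\"ais\"al\"a \cite{TV}. Step 3 is a variant of the centre of mass of Karcher \cite{K}. Gluing local smoothings by a partition of unity and then correcting the error is the technique by which Arbieto and Matheus \cite{AM} regularize divergence-free vector fields. Their correction solves a divergence equation. Ours, in the next section, solves Gray's equation.
\end{remark}

\section{Lipschitz Contact Homeomorphisms in Dimension Three are Limits of Contactomorphisms}\label{s.main}

M\"uller and Spaeth \cite{MS} proved the contact version of the Eliashberg--Gromov theorem: \emph{a diffeomorphism which is a uniform limit of contactomorphisms is a contactomorphism}. The homeomorphisms which are such limits have since been studied in their own right; see for instance \cite{U,DS}.

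Definitions of a metric nature have been considered as well. Massot \cite[Section 5.3.3]{Ma} proposed the homeomorphisms that are bi-Lipschitz for $d_c$ as an alternative notion of contact homeomorphism (see the discussion in \cite{U}). Prasolov \cite{P1,P2} introduced Riemannian bi-Lipschitz contact homeomorphisms of three-manifolds in his theory of Legendrian Lavrentiev links. Lipschitz symplectic maps and manifolds are studied in \cite{H,J}.

The smoothing results closest to ours assume a continuous derivative, a small Lipschitz perturbation, or a special form of the map:
\begin{itemize}
\item \emph{Diffeomorphisms of class $C^1$ can be smoothed} in the symplectic case (Zehnder \cite{Z}), in the volume preserving case (Avila \cite{Av}) and in the contact case (Gong and Hu \cite[Section 3.3]{GH}).
\item Humili\`ere \cite{H} used generating functions to show that \emph{compactly supported bi-Lipschitz symplectic maps of zero flux which are Lipschitz close to the identity, and their products, are limits of smooth symplectomorphisms}.
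\item Contact maps of the Heisenberg group which are lifts of planar maps are studied in \cite{BHT}, and the approximation of lifts is considered in \cite{C}.
\end{itemize}
For a general bi-Lipschitz map, convolution need not even produce an immersion, and no generating function is available. The following theorems need none of these assumptions.

\begin{maintheorem}\label{t.A}
Let $f:(M,\xi)\to(M',\xi')$ be a homeomorphism of contact three-manifolds which is locally bi-Lipschitz for Riemannian distances. Suppose that $Df(\xi)=\xi'$ almost everywhere. Then on every compact set $Q\subset M$, the map $f$ is a uniform limit of smooth contact embeddings of a neighbourhood of $Q$. If $M$ is closed, $f$ is a uniform limit of smooth contactomorphisms $M\to M'$.
\end{maintheorem}

\begin{maintheorem}\label{t.B}
The conclusions of Theorem~\ref{t.A} hold for every admissible homeomorphism of contact three-manifolds. In particular, they hold if $f$ is locally bi-Lipschitz for the Carnot--Carath\'eodory distances and locally H\"older of some exponent greater than $1/2$ for the Riemannian distances.
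\end{maintheorem}

\subsection{Proof of Theorem~\ref{t.B}}

Choose $Q_0,\dots,Q_3$ as in Section~\ref{s.lemmas}, with $Q\subset\inter Q_0$, and let $g_r$ be given by Lemma~\ref{l.smoothing}. By property (i), $g_r\to f$ uniformly. On $\inter Q_1$ consider the forms
\[
\alpha_t=(1-t)\,\alpha+t\,g_r^*\alpha',\qquad t\in[0,1].
\]

\begin{lemma}\label{l.gray}
For small $r$, every $\alpha_t$ is a contact form. Let $X_t$ be the vector field determined by
\begin{equation}\label{e.gray}
X_t\in\ker\alpha_t,\qquad\iota_{X_t}d\alpha_t=-\dot\alpha_t\quad\text{on }\ker\alpha_t .
\end{equation}
Then the norm of $X_t$ in the fixed metric $e+\alpha^2$ tends to $0$ with $r$, uniformly on $[0,1]\times\inter Q_1$.
\end{lemma}

\begin{proof}
Take a blow-up as in property (ii), and compute at the origin of the flat chart. By \eqref{e.forms} and properties (i) and (ii),
\[
s^{-1}g_r^*\alpha'\to\lambda\,dz,\qquad r^{-2}g_r^*d\alpha'\to\hat\omega,
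\]
where $\hat\omega$ is a $2$-form whose restriction to the horizontal plane is $\det A\,dx\wedge dy$. Hence, uniformly in $t$,
\[
s^{-1}\alpha_t\to(1-t+t\lambda)\,dz,\qquad
r^{-2}d\alpha_t\to(1-t)\,dx\wedge dy+t\,\hat\omega .
\]
The second limit restricts to $(1-t+t\det A)\,dx\wedge dy$ on the horizontal plane. Both $1-t+t\lambda$ and $1-t+t\det A$ are positive on $[0,1]$. Thus $\ker\alpha_t$ converges to the horizontal plane, and $r^{-2}d\alpha_t$ stays uniformly non-degenerate on it. So $\alpha_t\wedge d\alpha_t\ne0$ for small $r$.

Next, $s^{-1}\dot\alpha_t\to(\lambda-1)\,dz$, so the restriction of $s^{-1}\dot\alpha_t$ to $\ker\alpha_t$ tends to zero. By \eqref{e.gray}, the norm of $X_t$ in the flat chart is $o(s/r^2)$. Since $s\le r$, the derivative of $\phi_{p,r}$ at the origin has norm $r$. So the norm of $X_t$ in the fixed metric is $o(s/r)$, which tends to zero by \eqref{e.scales}.

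Every blow-up has a subsequence of this kind, so both assertions hold uniformly.
\end{proof}

By Lemma~\ref{l.gray}, for small $r$ the flow $\Phi_t$ of $X_t$ is defined near $Q_0$ for $0\le t\le1$, and $\Phi_1$ tends uniformly to the identity. Equation \eqref{e.gray} is the one used to prove Gray's theorem \cite[Theorem 2.2.2]{G}. It implies that $\Phi_t^*\alpha_t$ is a positive multiple of $\alpha$. Therefore
\[
f_r=g_r\circ\Phi_1
\]
pulls $\alpha'$ back to a positive multiple of $\alpha$. In particular $f_r$ is a contact local diffeomorphism. It converges uniformly to $f$ on $Q_0$.

It remains to prove injectivity. Take an open set $U\supset Q$ with closure in $\inter Q_0$. Choose $\varrho>0$ such that the closed balls $B_p$ of radius $\varrho$ about the points $p\in U$ are embedded balls contained in $Q_0$. Since $f$ is a homeomorphism, the distance from $f(p)$ to $f(Q_0\setminus\inter B_p)$ has a positive lower bound, independent of $p\in U$. So for small $r$, all preimages of $f_r(p)$ in $Q_0$ lie in the interior of $B_p$. Moreover, the degree of $f_r|_{B_p}$ over $f_r(p)$ equals that of $f|_{B_p}$ over $f(p)$, which is $\pm1$. As $f_r$ is a local diffeomorphism on the connected set $B_p$, all preimages count with the same sign. Hence there is only one, and $f_r$ is injective on $U$.

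If $M$ is closed, take $Q=M$. The image of $f_r$ is open and closed in $M'$, so $f_r$ is a contactomorphism. \qed

\subsection{Proof of Theorem~\ref{t.A}}

We check that $f$ is admissible. Condition (H2) is clear.

For (H1), work in a Darboux chart on which $f$ is $L$-Lipschitz, and let $c:[0,1]\to\R^3$ be a short piecewise smooth curve tangent to $\xi$. Its Heisenberg translates $c_P$, for small $P\in\R^3$, are also tangent to $\xi$. For each $t$ the map $P\mapsto c_P(t)$ preserves Lebesgue measure. By Fubini's theorem, almost every $P$ has the following property: for almost every $t$, the map $f$ is differentiable at $c_P(t)$ and sends $\xi$ to $\xi'$ there. For such $P$ the Lipschitz curve $f\circ c_P$ is tangent to $\xi'$ almost everywhere, so
\[
d'_c\big(f(c_P(0)),f(c_P(1))\big)\le L\cdot\operatorname{length}(c_P).
\]
Let $P\to0$ and take the infimum over $c$. This shows that $f$ is locally Lipschitz from $d_c$ to $d_c'$.

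Bi-Lipschitz maps preserve null sets, so $f^{-1}$ satisfies the same hypotheses as $f$. This gives (H1), and Theorem~\ref{t.B} applies. \qed

\section{Tightness is a Lipschitz Invariant}

We now deduce the invariance statements. Each of them applies in particular to the maps of Theorem~\ref{t.A}.

\begin{corollary}\label{c.class}
If there is an admissible homeomorphism between two closed contact three-manifolds, then they are smoothly contactomorphic.
\end{corollary}

This is immediate from Theorem~\ref{t.B}. The local form of that theorem gives a statement which needs no compactness.

\begin{corollary}
There is no admissible homeomorphism from an overtwisted contact three-manifold onto an open subset of a tight one.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t.B} with $Q$ an overtwisted disc. Its image under a smooth contact embedding of a neighbourhood is an overtwisted disc in the tight manifold, which is impossible.
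\end{proof}

Results on uniform limits of contactomorphisms also become available for admissible maps. For example, Dimitroglou Rizell and Sullivan \cite[Theorem D]{DS} proved the following: \emph{if a homeomorphism of a closed contact three-manifold is a uniform limit of contactomorphisms and maps a Legendrian knot onto a smooth knot, then the image is Legendrian and is also the image of the original knot under a contactomorphism}. After identifying the two manifolds by Corollary~\ref{c.class}, we obtain:

\begin{corollary}
Suppose that an admissible homeomorphism between closed contact three-manifolds maps a smooth Legendrian knot $K$ onto a smooth knot $K'$. Then some smooth contactomorphism maps $K$ onto $K'$.
\end{corollary}

\begin{remark}
We make no claim about maps which satisfy (H1) alone. Condition (H2) is what makes the blow-ups in Lemma~\ref{l.blowup} products. We also make no claim in dimension five or more. The proof uses twice that the contact planes are two-dimensional: in solving the Beltrami equation, and in Lemma~\ref{l.gray}, where a convex combination of positive area forms is again an area form.
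\end{remark}

\end{document}
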